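\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\title[Witt vector cohomology of klt singularities]
{Witt vector cohomology of klt singularities and log Fano varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{step}{Step}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{nothing}[thm]{}

\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\ddiv}{\operatorname{div}}
\newcommand{\df}{\operatorname{def}}
\newcommand{\ed}{\operatorname{ed}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\MO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
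\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\m}{\mathfrak{m}}

\begin{document}

\begin{abstract}
We prove that the higher Witt vector cohomology of a log Fano variety over a perfect field of characteristic $p>0$ is torsion, in every dimension and for every $p$. Over $\F_q$, the number of rational points of such a variety is therefore $1$ modulo $q$. The main step is local: the fibres of a quasi-resolution of a klt singularity have the rational Witt vector cohomology of a point. We use neither resolution of singularities in higher dimensions nor the minimal model program. The klt condition is understood in the uniform sense, which is the usual one whenever a log resolution exists.
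\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In characteristic zero, Kawamata--Viehweg vanishing has two basic consequences: klt singularities are rational, and the structure sheaf of a log Fano variety has no higher cohomology. Both are false in positive characteristic \cite{Tot19}, the second even for smooth Fano varieties \cite{WW26}. They are expected to survive if $\MO_X$ is replaced by $W\MO_X$ and $p$ is inverted.

Tanaka \cite{Tan22} proved a Kodaira vanishing theorem for the Witt canonical sheaf, and Baudin \cite{Bau25} proved the Grauert--Riemenschneider vanishing that had motivated it. The two consequences above do not follow formally, because the Witt canonical sheaf is not the Teichm\"uller lift of $\omega_X$. Their expected analogues are raised as a problem in \cite[Section 1.2]{Bau25}. In this paper we prove the analogue for log Fano varieties, and the analogue for klt singularities in its fibrewise form.

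Let $(X,\Delta)$ be a pair with log discrepancy function $A$. We call it \emph{uniformly klt} if, for every affine open $U\subset X$ and every nonzero $g\in\MO_X(U)$, there is $C>0$ such that $\ord_E(g)\le C\cdot A(\ord_E)$ for all prime divisors $E$ over $U$. In other words, the pair stays klt after adding a small multiple of any effective Cartier divisor.

\begin{thm}[cf. Theorem \ref{t-fano}]\label{intro-1}
Let $k$ be a perfect field of characteristic $p>0$. Let $(X,\Delta)$ be a geometrically connected projective uniformly klt pair over $k$ such that $-(K_X+\Delta)$ is nef and big. Then
\begin{enumerate}
\item $H^i(X,W\MO_X)\otimes_\Z\Q=0$ for every $i>0$, and
\item if $k=\F_q$, then $\#X(\F_q)\equiv 1 \pmod q$.
\end{enumerate}
\end{thm}

We say that a proper morphism $f:V'\to V$ is \emph{$W\MO$-acyclic} if
\[
H^i_c(Z,W\MO_Z)_\Q\to H^i_c(f^{-1}(Z),W\MO_{f^{-1}(Z)})_\Q
\]
is bijective for every $i$ and every locally closed $Z\subset V$. Over $\F_q$ this implies $\#V'(\F_q)\equiv\#V(\F_q) \pmod q$. Theorem \ref{intro-1} is a special case of the following.

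\begin{thm}[cf. Theorem \ref{t-local}, Theorem \ref{t-fano}]\label{intro-2}
Let $(X,\Delta)$ be a uniformly klt pair over a perfect field of characteristic $p>0$.
\begin{enumerate}
\item Every quasi-resolution $Y\to X$ is $W\MO$-acyclic.
\item Let $f:X\to S$ be a projective morphism of varieties such that $f_*\MO_X=\MO_S$ and $-(K_X+\Delta)$ is $f$-nef and $f$-big. Then $f$ is $W\MO$-acyclic.
\end{enumerate}
\end{thm}

Quasi-resolutions (Subsection \ref{ss-notation}) exist in all dimensions and include projective resolutions.

\begin{rem}
For smooth Fano varieties, Theorem \ref{intro-1} is due to Esnault \cite{Esn03}. The relation between singularities and point counts on fibres was studied by Blickle--Esnault \cite{BE08} and Chatzistamatiou--R\"ulling \cite{CR12}. Gongyo--Nakamura--Tanaka \cite{GNT19} treated klt singularities and log Fano varieties of dimension three for $p>5$. Hacon--Witaszek treated klt singularities of dimension three for all $p$ \cite{HW22}, and of dimension four for $p>5$ assuming log resolutions \cite{HW23}. These three papers rely on the minimal model program. See \cite{BBP26} for recent results on log canonical threefolds.
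\end{rem}

\begin{rem}
A klt pair that has a log resolution is uniformly klt, and so is a strongly $F$-regular pair. We do not prove that every klt pair is uniformly klt. Recent announcements on resolution in positive characteristic are reported in \cite{Rep26}, and nothing below depends on them.
\end{rem}

\begin{rem}
The slope zero part of Theorem \ref{intro-2}(1) gives $H^i_{\text{\'et}}(Y_{\bar x},\Q_p)=0$ for $i>0$ and every geometric point $\bar x$. This is the stalkwise form of $\Q_p$-rationality. We do not claim that the higher direct images of the Zariski sheaf $W\MO_{Y,\Q}$ vanish, since that would require a base change theorem in addition.
\end{rem}

\subsection{Description of proofs}

Part (2) of Theorem \ref{intro-2} follows from part (1) by taking a cone. For (1), we fix a point $o\in X$ and contract the fibre $Y_o$ along trees of rational curves.

\subsubsection{Concentration at a valuation}
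We choose a valuation $v_\infty$ that is as large as possible relative to its log discrepancy. It plays the role of a Kolly\'ar component, but it need not be divisorial.

We cover a neighbourhood of $o$ by curve germs through $o$. As in Mori's argument \cite{Mor79}, we compose them with a high power of Frobenius, so that their genera and singularities become negligible. We then deform these maps while forcing a large contact with a divisor close to $v_\infty$. The deformations are encoded in finite-dimensional schemes similar to Drinfeld's models of arc spaces \cite{Dri02}. Their dimensions are controlled by log discrepancies, as in \cite{DL99,ELM04,Zhu13}.

Outside a locus of very large codimension, a test function has few zeros on the deformed curve besides the forced ones. An estimate of Harnack type then shows that each point of $Y_o$ is joined by a tree to the centre of $v_\infty$. Witt Kodaira vanishing, in Baudin's form, allows us to discard the exceptional locus. The cohomology of $Y_o$ is therefore detected on a single irreducible variety (Proposition \ref{p-homotopy}).

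\subsubsection{Rational chain connectedness}
It remains to show that $Y_o$ is rationally chain connected (Theorem \ref{t-rcc}). In characteristic zero this is due to Hacon--McKernan \cite{HM07}; see \cite{JLR26} for globally $F$-regular varieties. We use bend-and-break and rigidity, in the spirit of \cite{KMM92}. Since $Y_o$ is reducible, it need not have a quotient by rational chains, and Proposition \ref{p-homotopy} serves as a substitute.

\section{Preliminaries}

\subsection{Notation}\label{ss-notation}

\begin{enumerate}
\item The field $k$ is perfect of characteristic $p>0$. Varieties are integral, separated and of finite type. An \emph{alteration} is a projective, surjective, generically finite morphism of varieties. A \emph{modification} is a birational alteration.
\item A \emph{pair} $(X,\Delta)$ consists of a normal variety and an effective $\Q$-divisor with $K_X+\Delta$ $\Q$-Cartier. A \emph{divisorial valuation} is $w=q\ord_E$, where $E$ is a prime divisor over $X$ and $q\in\Z_{\ge0}$. We set $A(w)=qA(\ord_E)$.
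\item A \emph{quasi-resolution} of a normal variety $X$ is a modification $Y\to X$ such that $Y$ is normal and has a finite surjective cover by a smooth variety. By \cite[Section 5]{dJ97}, $X$ has a purely inseparable alteration by a finite quotient of a smooth variety. Normalising a Frobenius twist of this quotient in $k(X)$ gives a quasi-resolution. Up to universal homeomorphisms, our definition includes that of \cite{CR12}.
\item For a reduced scheme $V$, we set $V_e=(V,\MO_V^{1/p^e})$. It maps to $V$, and is isomorphic to $V$ as an abstract scheme.
\item A \emph{tree} is a point or a connected proper nodal curve of arithmetic genus zero. A \emph{family of trees} is a proper morphism whose reduced geometric fibres are trees.
\item A proper surjection is \emph{covering} if, after any base change to a connected noetherian scheme, every connected component of the source surjects onto the base. This property is stable under composition and base change. It holds if the geometric fibres are connected. It also holds for an alteration of a normal variety, because the finite part of its Stein factorisation is universally open.
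\item A \emph{trait} is the spectrum of a complete discrete valuation ring with algebraically closed residue field. A trait \emph{centred at} a point $b$ of a variety maps its closed point to $b$ and its generic point to the generic point.
\end{enumerate}

\subsection{Witt vector cohomology}

We write $H^i_c(V)$ for $H^i_c(V,W\MO_V)_\Q$, and omit the subscript if $V$ is proper. By definition it is $H^i(\overline V,WI)_\Q$, where $I$ is the ideal of the boundary in a compactification. By \cite[Theorem 1.1]{BBE07}, it is the part of slope $<1$ of rigid cohomology with compact supports. It has excision and Mayer--Vietoris sequences, it is invariant under universal homeomorphisms, and $H^*_c(V\times\A^1)=0$. Over $\F_q$, the trace formula shows that it determines $\#V(\F_q)$ modulo $q$.

\begin{thm}[{\cite[Theorem B]{Bau25}}]\label{t-baudin}
Let $V$ be a smooth proper variety over $k$, and let $D$ be an effective, big and semi-ample divisor with ideal $I_D$. Then $H^i(V,WI_D)_\Q=0$ for $i<\dim V$.
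\end{thm}

\begin{prop}\label{p-coh}
\begin{enumerate}
\item Let $g:V'\to V$ be an alteration. Assume either that $V$ is smooth, or that $V$ is normal and $g$ is finite. Then $H^*_c(Z)\to H^*_c(g^{-1}(Z))$ is injective for every locally closed $Z\subset V$.
\item A family of trees induces an isomorphism on $H^*_c$.
\item If a smooth variety $U$ is an alteration of an affine variety, then $H^i_c(U)=0$ for $i<\dim U$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $Z'\to Z$ be finite and surjective, and let a finite group $G$ act on $Z'$ over $Z$, transitively on the geometric fibres. Then $Z'/G\to Z$ is a universal homeomorphism, so
\begin{equation}\label{e-inv}
H^*_c(Z)=H^*_c(Z')^G.
\end{equation}
After passing to a normal closure, this gives the finite case of (1). In the smooth case, we may assume that $V'$ is smooth and $Z$ is closed. Under Poincar\'e duality for rigid cohomology \cite{Ber97}, the transpose of $g^*:H^*_{Z,\rm rig}(V)\to H^*_{g^{-1}(Z),\rm rig}(V')$ is a map $g_*$ on compactly supported cohomology with $g_*g^*=\deg g$. This proves (1).

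For (2), excision and (\ref{e-inv}) allow us to stratify the base and pass to finite covers of the strata. We may thus assume that there is a section whose complement is stratified by trivial $\A^1$-bundles. The assertion is then clear.

For (3), compactify the affine variety with an ample boundary divisor. Choose a smooth projective alteration of this compactification that dominates a compactification of $U$, and apply Theorem \ref{t-baudin} and (1).
\end{proof}

The following device lets us treat a non-closed point as a closed one.

\begin{nothing}\label{n-H}
Let $Z_0$ be a variety over a perfect field $k_0$, and let $k$ be an algebraic closure of $k_0(Z_0)$. Consider the directed system of smooth affine $k_0$-varieties $S$ obtained by normalising a normal open subset of $Z_0$ in a finite normal subextension of $k$. A separated $k$-scheme $V$ of finite type spreads out to an $S$-scheme $V_S$ for large $S$. We set
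\[
\sH^i_c(V)=\varinjlim_{S_0}\ \prod_{S\ge S_0}H^i_c(V_S).
\]
This is functorial for proper morphisms. A pullback is injective, or surjective, if and only if it is so for all large $S$. The hypotheses in Proposition \ref{p-coh} spread out, so that proposition holds for $\sH^*_c$, as do excision and Mayer--Vietoris. Whenever $\sH$ appears, such data are understood to be fixed. If $Z_0=\Spec k$, then $\sH=H$.
\end{nothing}

\subsection{A local Lefschetz lemma}

In this subsection and the next, $k$ is algebraically closed.

\begin{lem}\label{l-lefschetz}
Let $M$ be an affine variety, let $M_0\subsetneq M$ be a closed subset defined by $n$ equations, and let $s\in M_0$ be a closed point. Let $\widetilde M\to M$ be an alteration, with a morphism to a quasi-projective variety $Y$ of dimension $n$. Let $F\subset\widetilde M$ be the closure of the inverse image of $M_0\setminus\{s\}$.

Then there are an alteration $\widetilde M'\to\widetilde M$ and a closed subset $\partial$ of the fibre $\cE=\widetilde M'_s$ such that $\partial$ maps into $F$ and
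\[
\sH^i_c(\cE\setminus\partial)=0,\qquad H^i_c((\cE\setminus\partial)\times_Y\ell)=0\qquad (i<\dim M-2n-1).
\]
Here $\ell$ is any closed subset of $Y_\Omega$, for any algebraically closed $\Omega\supset k$.
\end{lem}

\begin{proof}
Let $t_1,\dots,t_n$ be the equations. On $\widetilde M\setminus F$ they have the same zero set as $\m_s$, so $\m_s^N\subset(t_1,\dots,t_n)$ there for some $N$. Choose a smooth $\widetilde M'$ dominating the blow-up of $\mathfrak b=(t_1,\dots,t_n)+\m_s^N$. Let $U_j\subset\widetilde M'$ be the open subset on which $t_j$ generates $\mathfrak b$, and set $\partial=\cE\setminus\bigcup U_j$. Then $\partial$ maps into $F$, and $\cE\cap U_j=\{t_j=0\}\cap U_j$.

Let $U$ be a non-empty intersection of one or more of the $U_j$ with the inverse image of an affine open subset of $Y$. Both $U$ and $U\setminus\cE$ are alterations of affine varieties. By Proposition \ref{p-coh}(3), $H^i_c(U\cap\cE)=0$ for $i<\dim M-1$. Each of $Y$ and $Y\setminus\ell$ is covered by $n+1$ affine open subsets. By Mayer--Vietoris, $H^i_c$ of its inverse image in $\cE\setminus\partial$ vanishes for $i<\dim M-2n$. Excision finishes the proof, and the same argument applies to $\sH$.
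\end{proof}

\subsection{Families of trees}

\begin{lem}\label{l-trees}
Let $\cD\to M$ be a smooth morphism of quasi-projective varieties, of relative dimension one, with a section. Fix finitely many rational maps from $\cD$ to projective varieties. Then there are an alteration $\widetilde M\to M$ and a modification $\widetilde\cD\to\cD_{\widetilde M}$ with the following properties. The scheme $\widetilde\cD$ is a nodal curve over $\widetilde M$, the given maps are morphisms on $\widetilde\cD$, and $\widetilde\cD\to\cD_{\widetilde M}$ is a family of trees. We may also assume that finitely many given sections lift to $\widetilde\cD$.
\end{lem}

\begin{proof}
Apply semistable reduction \cite[Theorem 2.4]{dJ97} to a compactification of the graph. The sections lift after a further modification of $\widetilde M$. Over a trait centred at any point of $\widetilde M$, we obtain a proper birational morphism from a normal surface to a regular surface. Its fibres are trees.
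\end{proof}

\subsection{Uniformly klt pairs}

\begin{lem}\label{l-uklt}
Let $(X,\Delta)$ be uniformly klt. Then so are the components of its base change to any perfect field, and so is $(X\times\A^1,\Delta\times\A^1+c(X\times 0))$ for every rational $0\le c<1$.
\end{lem}

\begin{proof}
Consider any affine pair with $r(K_X+\Delta)\sim0$. Choose a finite, generically \'etale morphism $(x_1,\dots,x_n):X\to\A^n$, and put $dx=dx_1\wedge\dots\wedge dx_n$. There is $\rho\in\MO(X)$ with $\ddiv\rho=r(\ddiv(dx)+\Delta)$. For $w=q\ord_E$, we have
\begin{equation}\label{e-A0}
A_0(w):=q(1+\ord_E(dx))=A(w)+\tfrac1r w(\rho).
\end{equation}
Logarithmic forms pull back to logarithmic forms, so $A_0(w)$ is at least the log discrepancy of $w|_{k(x)}$ on $\A^n$. On a smooth variety, the log canonical threshold is at least the inverse of the multiplicity (cf. \cite{Zhu13}). Hence $w(g)\le\deg(\mathrm{Nm}\,g)\,A_0(w)$ for nonzero $g\in\MO(X)$. It follows that the pair is uniformly klt as soon as $w(\rho)\le CA(w)$ for some $C>0$ and all $w$.

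Now let $w$ be a divisorial valuation on the base change or on the product. Its restriction $w_0$ to $k(X)$ is divisorial. Computing on a smooth model that contains the divisor of $w_0$, we obtain $A(w)\ge A(w_0)$ in the first case and $A(w)\ge A(w_0)+(1-c)w(X\times0)$ in the second. The criterion above therefore applies.
\end{proof}

\section{Deformations of curve germs}

In this section, we introduce the defect of a family of curve germs. The main result is that Frobenius multiples of a germ have deformations of bounded defect (Proposition \ref{p-bounded}).

\begin{nothing}[Setting]\label{n-setting}
Until the end of Subsection \ref{ss-rcc}, the field $k$ is algebraically closed. We fix a uniformly klt pair $(X=\Spec R,\Delta)$ of dimension $n\ge2$ with $r(K_X+\Delta)\sim0$, and a closed point $o\in X$.

Fix a finite, generically \'etale morphism $\pi=(x_1,\dots,x_n):X\to\A^n$ of degree $D$ with $\pi(o)=0$, and let $\rho$ be as in (\ref{e-A0}). Choose a nonzero $z\in R$ that generates $k(X)$ over $k(x)$, and that vanishes at $o$ but at no other point of $\pi^{-1}(0)$. Let $P(x,z)$ be its minimal polynomial, and set
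\[
R'=k[x,z]/(P),\qquad X'=\Spec R',\qquad \m=(x,z),\qquad h_0=x_1\operatorname{disc}_z(P).
\]
Then $h_0\in(P,P_z)$ and $h_0R\subset R'$. We call a nonzero $h\in k[x]$ \emph{admissible} if $h_0\rho$ divides $h$ in $R'$. By taking norms, any finite set of nonzero elements of $R'$ has an admissible common multiple. In this section we fix an admissible $h$.
\end{nothing}

\subsection{The defect}

\begin{lem}\label{l-newton}
Let $(B,I)$ be a henselian pair over $k$, and let $x\in B^n$ and $z\in B$. Assume that $h=h(x)$ is a non-zero-divisor in $I$, and that $P(x,z)\in h^jB$ with $j\ge3$. Then $P(x,-)$ has a unique root $z^*\equiv z \bmod h^2$, and $z^*\equiv z\bmod h^{j-1}$. The same holds with $h_0$ in place of $h$.
\end{lem}

\begin{proof}
Since $h\in(P,P_z)$, the element $P_z(x,z)$ divides $h$. Write $P(x,z)=P_z^2\epsilon$ with $\epsilon\in hB$. Substituting $z+P_z\epsilon y$ leads to an equation $1+y+\epsilon y^2(\cdots)=0$, which has a solution by Hensel's lemma. For two roots $z_1,z_2\equiv z\bmod h^2$, the product of $z_1-z_2$ and a unit multiple of $P_z$ is zero. Hence $z_1=z_2$.
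\end{proof}

Let $K\supset k$ be algebraically closed. A \emph{family of curves} is a flat affine morphism $\cC\to T$ of $K$-schemes of finite type whose geometric fibres are reduced of pure dimension one.

\begin{dfn}
Let $\cM(\cC/T)$ be the $T$-scheme parametrising triples $\xi=(Q,x,z)$, where $Q$ is a relative effective Cartier divisor finite over the base, $x\in\MO_{4Q}^n$ and $z\in\MO_{3Q}$, subject to the following conditions.
\begin{enumerate}
\item $h(x)$ generates the ideal of $Q$ in $4Q$.
\item $P(x,z)=0$ in $\MO_{3Q}$.
\item For lifts of $x$ and $z$ to the henselisation along $Q$, the root $z^*$ is congruent to $z$ modulo $h^3$.
\end{enumerate}
By Lemma \ref{l-newton}, condition (3) is closed and independent of the lifts. Thus $\cM(\cC/T)$ is a locally closed subscheme of a vector bundle over an open subset of the Hilbert scheme of points.
\end{dfn}

This scheme depends only on \'etale neighbourhoods of the divisors $Q$, and forgetting $z$ is quasi-finite. Addition of triples with disjoint supports is \'etale, since idempotents lift uniquely.

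If $g\in R'$ divides $h$, then $g(x,z)$ defines a relative Cartier divisor contained in $Q$. For a geometric point $\xi$ and a point $c$ of the curve, let $\ord_cg(\xi)$ be the length of this divisor at $c$. It is the sum of the orders on the branches at $c$. By flatness, orders add up when points collide under specialisation. We put $\ord_c\rho=\ord_c(h_0\rho)-\ord_ch_0$ and
\[
\ed(\xi)=4n\deg Q-\frac1r\sum_{c\in Q}\ord_c\rho(\xi).
\]
This \emph{expected dimension} is locally constant on $\cM(\cC/T)$.

\begin{dfn}
For a geometric point $\xi$ of $\cM(\cC/T)$, let $\dim\xi$ be the dimension of the closure of its image. For a set $I$ of points of $Q$, with complement $I^c$, let $\xi_I$ be the part of $\xi$ supported on $I$. In particular, $\xi_\emptyset$ is the image of $\xi$ in $T$. The \emph{defect} of $\xi$ is
\[
\df(\xi)=\max_I\big(\ed(\xi_I)-\dim\xi+\dim\xi_{I^c}\big).
\]
The defect of a subvariety is that of its generic point. A \emph{deformation} of a $K$-point $s$ is a geometric point that specialises to $s$.
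\end{dfn}

\begin{lem}\label{l-formal}
\begin{enumerate}
\item If $\xi$ specialises to $\xi'$, then $\df(\xi')\le\df(\xi)+\dim\xi-\dim\xi'$.
\item We have $\df(\xi_I)\le\df(\xi)$. If $T=\Spec K$ and $\xi_1,\xi_2$ are independent points with disjoint supports, then $\df(\xi_1+\xi_2)\le\df(\xi_1)+\df(\xi_2)$.
\item The defect of $\xi$ may be computed in the geometric fibre over its image in $T$. It does not increase if $K$ is replaced by a smaller field of definition of $\cC\to T$.
\end{enumerate}
\end{lem}

\begin{proof}
Since addition is \'etale, each decomposition of $\xi'$ is the specialisation of a decomposition of $\xi$. This gives (1). The other assertions hold because $\dim\xi-\dim\xi_{I^c}$ is the transcendence degree of $\xi_I$ over $K(\xi_{I^c})$.
\end{proof}

\begin{lem}\label{l-arc}
Let $C$ be a smooth curve over $K$, let $\xi$ be a geometric point of $\cM(C)$, and let $c_1,\dots,c_l\in C(K)$ be distinct. Then there are divisorial valuations $w_j$ on $X$ such that $w_j(g)=\ord_{c_j}g(\xi)$ for all $g\mid h$, and
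\[
0\le A(w_j)\le\ed(\xi_{c_j})-\dim\xi_{c_j}.
\]
In particular, $\sum_jA(w_j)\le\df(\xi)$.
\end{lem}

\begin{proof}
If $c_j\notin Q$, take $w_j=0$. Otherwise let $t$ be a local parameter at $c=c_j$, and put $L=4\ord_ch(\xi)$. Represent $x$ by a polynomial $x(t)$ of degree $<L$, over a field $K'$ of finite transcendence degree over $k$.

For indeterminates $\eta=(\eta_1,\dots,\eta_n)$, Lemma \ref{l-newton} extends $x(t)+t^L\eta$ to an injection $R'\to K'[\eta][[t]]$. The $t$-adic order $w$ has the required values on the divisors of $h$. It is the restriction of a divisorial valuation of a finitely generated field, so $w=q\ord_E$ for a smooth divisor $E$ on a smooth model $Y^\circ$. It does not change if $\eta$ is replaced by a generic polynomial of degree $<L'-L$, with $L'\gg0$. The resulting jet of $x$ modulo $t^{L'}$ has transcendence degree at least $\dim\xi_c+n(L'-L)$ over $k$.

Shrink $Y^\circ$ so that $\ddiv(dx)$ is supported on $E$. The jets modulo $t^{L'}$ on $Y^\circ$ with contact $q$ along $E$ form a variety of dimension $nL'-q$. Put $\nu=q\ord_E(dx)$. The map to the jets of $\A^n$ has fibres of dimension at least $\nu$. Indeed, by elementary divisors, the perturbations divisible by $t^{L'-\nu}$ that are killed by the Jacobian matrix form a space of dimension $\nu$. Hence
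\[
\dim\xi_c+n(L'-L)\le nL'-A_0(w),
\]
which is the desired inequality by (\ref{e-A0}). For the last assertion, take $I=\{c_1,\dots,c_l\}\cap Q$ in the definition of the defect.
\end{proof}

\begin{lem}\label{l-normal}
Let $\nu:\widetilde C\to C$ be the normalisation of a reduced affine curve over $K$. Let $\mathfrak c\subset\MO_{\widetilde C}$ be the conductor, of colength $\delta_C$.
\begin{enumerate}
\item For every geometric point $\xi$ of $\cM(C)$, we have $|\df(\nu^*\xi)-\df(\xi)|\le n\delta_C$.
\item Let $s\in\cM(C)(K)$, and assume that the divisor of $\nu^*s$ contains $V(\mathfrak c)$. For every deformation $\widetilde\xi$ of $\nu^*s$, there is a deformation $\xi$ of $s$ such that $\nu^*\xi$ is a specialisation of $\widetilde\xi$ of codimension at most $(n+2)\delta_C$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The point $\nu^*\xi$ determines a lift of $x$ modulo $h^4\MO_{\widetilde C}$, whereas $(Q,x)$ depends only on its class modulo $h^4\mathfrak c$. Thus the fibres of $\nu^*$ have dimension at most $n\delta_C$.

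It remains to see that the maximum defining $\df(\nu^*\xi)$ is attained on a union of fibres of $\nu$. Adding a $K$-point $c$ to $I$ increases $\ed$ by $\ed((\nu^*\xi)_c)$, and decreases the dimension of the complementary part by at most $\dim(\nu^*\xi)_c$. By Lemma \ref{l-arc}, the net change is non-negative.

(2) On the closure of $\widetilde\xi$, impose the conditions that $Q\supset V(\mathfrak c)$ and that $(x,z)$ agree with $s$ modulo $\mathfrak c$. These are $(n+2)\delta_C$ equations. Take an irreducible component through $\nu^*s$. Near this point, choose a lift of $x$ to $\widetilde C$ whose value at $\nu^*s$ lifts $s$. Both this lift and the root $z^*$ are congruent modulo $\mathfrak c$ to functions on $C$, so they descend to $C$. They define the required deformation.
\end{proof}

\subsection{Frobenius multiples}

From now on, $O(1)$ denotes a quantity bounded independently of $e$.

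\begin{nothing}\label{n-section}
Let $\cC\to T$ be a family of curves over a normal $K$-variety. Let $\varphi:\cC\to X'$ be a morphism such that $h$ is a non-zero-divisor on every fibre, and let $c_0\in V(h)$ be a $K$-point over $t_0\in T$.

After passing to an \'etale neighbourhood of $t_0$, there is an open and closed part $Q$ of $V(h)$ that is finite over $T$ and has $c_0$ as its only point over $t_0$. The composite $\varphi_e:\cC_e\to\cC\to X'$, restricted to neighbourhoods of $Q$, defines a section
\[
s_e:T_e\to\cM(\cC_e/T_e).
\]
We use the same symbol for the induced points on the normalised fibres.

Let $M$ be a subvariety containing this section. Near $s_e(t_0)$, lift $x$ to $M\times_{T_e}\cC_e$, compatibly with $\varphi_e$ over the section. Lemma \ref{l-newton} gives a morphism to $X'$ on an \'etale neighbourhood of $(s_e(t_0),c_0)$. We call it a \emph{realisation} of $M$.
\end{nothing}

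\begin{lem}\label{l-spread}
In the situation of \ref{n-section}, let $e\gg0$, and let $\widetilde\xi$ be a deformation of $s_e$ on the normalised geometric generic fibre.
\begin{enumerate}
\item There is a closed subvariety $M\subset\cM(\cC_e/T_e)$ containing $s_e(T_e)$, with $\df(M)\le\df(\widetilde\xi)+O(1)$, whose generic point pulls back to a specialisation of $\widetilde\xi$.
\item Let $\xi_0$ be the pullback to the normalised fibre over $t_0$ of a generic point of $M_{t_0}$ that specialises to $s_e(t_0)$. Then $\df(\xi_0)\le\df(\widetilde\xi)+O(1)$.
\item For $b\in M_{t_0}$ and $g\mid h$, we have $\ord_{c_0}g(b)\ge\sum_c\ord_cg(\widetilde\xi)$, where $c$ runs over the support of $s_e$.
\end{enumerate}
\end{lem}

We call $\xi_0$ a \emph{limit} of $\widetilde\xi$.

\begin{proof}
The colengths of the conductors do not depend on $e$, while the multiplicities of the divisor of $s_e$ are at least $p^e$. Apply Lemma \ref{l-normal} near $Q$ on the geometric generic fibre, and take the closure. This gives (1).

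Every component of $M_{t_0}$ has codimension at most $\dim T$. Thus (2) follows from Lemmas \ref{l-formal} and \ref{l-normal}. Finally, (3) holds because all the points $c$ specialise to $c_0$.
\end{proof}

For $\Gamma\in K[u]^n$ with $h(\Gamma)\ne0$, we have the reduced curve
\[
C_\Gamma=\{(u,z)\mid P(\Gamma(u),z)=0\}\to X'.
\]
As $\Gamma$ varies, these form flat families. If $\Gamma(0)=0$, we call the points of the normalisation $\widetilde C_\Gamma$ over $(0,0)$ \emph{punctures}. There are at most $D$ of them.

\begin{rem}\label{r-poly}
We shall use the following identifications. The first two follow from Lemma \ref{l-newton}. The third holds because $C_\Gamma$ is generically \'etale over the $u$-line.
\begin{enumerate}
\item Let a smooth curve germ with parameter $u$ map to $X'$, with $x\equiv\Gamma(u)\bmod h^4$. Then $C_\Gamma$ has a branch, \'etale over the $u$-line, that defines the same points $s_e$.
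\item If $\Gamma\equiv\Gamma'\bmod h(\Gamma)^4$ in $K[[u]]$, then the branches of $C_\Gamma$ and $C_{\Gamma'}$ over $u=0$ are identified, together with their points $s_e$.
\item The normalisation of $C_{\Gamma(u^{p^j})}$ is $(\widetilde C_\Gamma)_j$.
\end{enumerate}
\end{rem}

\begin{prop}\label{p-bounded}
Let $\varphi:C\to X$ be a morphism from a smooth curve over $K$ with $\varphi^*h\ne0$. Let $s_e$ be the associated points, supported at a given $c\in C(K)$. Then $s_e$ has a deformation of defect $O(1)$.
\end{prop}

\begin{proof}
Assume first that $\varphi(c)$ lies in the smooth locus $X^{\rm sm}$. Consider the scheme $\mathcal N$ of pairs $(Q,f:4Q\to X^{\rm sm})$ on $C_e$ such that $f^*h$ generates the ideal of $Q$. In degree $q$, it is locally cut out by $q$ equations in a smooth scheme of dimension $q+4nq$. So its components have dimension at least $4nq$.

A fibre of $\mathcal N\to\cM(C_e)$ has tangent space contained in the kernel of $d\pi$ on $f^*T_X$. This kernel has dimension at most $\deg f^*\ddiv(dx)\le\frac1r\deg f^*\ddiv(\rho)$. Hence the image of every component of $\mathcal N$ has at least the expected dimension. When $Q$ is decomposed, $\mathcal N$ is \'etale locally a product of two schemes of the same kind. The image of a component through $\varphi_e$ therefore has defect zero.

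In general, by Remark \ref{r-poly}(1), we may assume that $(C,c)$ is a branch of some $C_\Gamma$. Consider the family $C_{\Gamma+a}$, where $a\in\A^n$. The generic translate of $\Gamma$ misses $\pi(X\setminus X^{\rm sm})$, which has codimension at least two. By the first case and Lemma \ref{l-formal}(2), the point $s_e$ on the normalised generic fibre has a deformation of defect zero. Take a limit at $a=0$, and keep the part that specialises to $c$.
\end{proof}

\begin{lem}\label{l-contact}
Let $v=\ord_E$, and let $\gamma$ be a smooth curve germ transversal to $E$ at a general point $c$. Put $m=p^e$. Then the associated point $s_e$ has a deformation $\xi$ with $\df(\xi)\le mA(v)$ and $\ord_cg(\xi)=mv(g)$ for all $g\mid h$.
\end{lem}

\begin{proof}
We may assume $v(h)>0$. Work on a smooth model on which $E$ is smooth and supports $\ddiv(h)$ and $\ddiv(dx)$. Put $q=mv(h)$. The jets of length $4q$ with contact exactly $m$ along $E$ form an irreducible variety of dimension $4nq-m$. As in the previous proof, its map to $\cM$ has fibres of dimension at most $m\ord_E(dx)$. Its image is supported at the single point $c$, so the assertion follows from (\ref{e-A0}).
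\end{proof}

\section{Concentration at an extremal valuation}

The goal of this section is Proposition \ref{p-homotopy}.

\subsection{An extremal valuation}

Let $\mathcal K\subset\R^{R'\setminus\{0\}}$ be the closure of the set consisting of $0$ and all $w/A(w)$, where $w\ne0$ is divisorial. It is compact, because $(X,\Delta)$ is uniformly klt. Its elements are real valuations that are non-negative on $R'$.

\begin{lem}\label{l-extremal}
There is $v_\infty\in\mathcal K$ with $v_\infty(\m)>0$ and the following property. Given a finite set $\Phi\subset R'\setminus\{0\}$ and $\epsilon>0$, there are a finite set $\Psi\supset\Phi$ of nonzero elements and $0<\delta\le\epsilon$ such that, whenever $\Lambda>0$ and divisorial valuations $w_1,\dots,w_D$ satisfy
\[
\sum_jA(w_j)\le(1+\delta)\Lambda,\qquad \sum_jw_j(g)\ge(v_\infty(g)-\delta)\Lambda\quad(g\in\Psi),
\]
we have, for all $g\in\Phi$,
\[
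\sum_jw_j(g)\le(v_\infty(g)+\epsilon)\Lambda,\qquad \sum_j|w_j(g)-A(w_j)v_\infty(g)|\le\epsilon\Lambda.
\]
\end{lem}

\begin{proof}
Well-order $R'\setminus\{0\}$. On $\mathcal K$, first maximise $w(\m)$, and then successively maximise each $w(g)$. By compactness, exactly one point $v_\infty$ remains, and $v_\infty(\m)>0$.

Suppose that there is a counterexample for every $(\Psi,\delta)$. Take a cluster point of the tuples $(A(w_j)/\Lambda,\ w_j/A(w_j))_j$, where $w_j=0$ contributes $(0,0)$. We obtain $\lambda_j\ge0$ and $\bar w_j\in\mathcal K$ with
\[
\sum\lambda_j\le1,\qquad \sum\lambda_j\bar w_j\ge v_\infty.
\]
Evaluating at a general linear combination of generators of $\m$ gives $\sum\lambda_j\bar w_j(\m)\ge v_\infty(\m)$. Hence $\sum\lambda_j=1$, and every $\bar w_j$ with $\lambda_j>0$ maximises $w(\m)$. By transfinite induction, each such $\bar w_j$ equals $v_\infty$. Both conclusions then hold near the cluster point, which is a contradiction.
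\end{proof}

\subsection{Transport to a generic line}

We now move the deformation of Lemma \ref{l-contact} to a curve that does not depend on $v$. It is essential that $\theta$ below is independent of $v$ and $h$.

\begin{prop}\label{p-line}
There is $\theta>0$ with the following property. Let $h$ be admissible, let $v=\ord_E$ be centred at $o$, and let $a\in K^n$ represent a $k$-generic point of $\PP^{n-1}$. Then there is $j\ge0$ such that, for $e\gg0$ and $m=p^{e-j}$, the point $s_e$ supported at the punctures of $C_{ua}$ has a deformation $\xi$ satisfying, for all $g\mid h$,
\begin{enumerate}
\item $\df(\xi)\le mA(v)+O(1)$,
\item $\sum_c\ord_cg(\xi)\ge mv(g)$, where $c$ runs over the punctures, and
\item $\ord_cg(\xi)\ge\theta\,mv(g)$ for every puncture $c$.
\end{enumerate}
\end{prop}

\begin{proof}
By Lemma \ref{l-formal}(3), we may enlarge $K$. After rescaling $u$, we may assume that $a$ belongs to a pair $(a,a')$ of independent generic vectors.

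\setcounter{step}{0}
\begin{step}
For a large power $N_1$ of $p$, the total space of the family $C_{\Gamma_\mu}$, where $\Gamma_\mu=\mu ua'+u^{N_1}a$, is unibranch at $(\mu,u,z)=0$.
\end{step}

Let $X_2\subset X_K$ be the inverse image of the plane $\{\alpha a'+\beta a\}$. Over $X\setminus\pi^{-1}(0)$, the incidence variety of points and planes is a Grassmann bundle, hence normal. Thus $X_2$ is unibranch away from $\pi^{-1}(0)$. Its completion at $o$ is cut out by $n-2$ equations in a complete local domain of dimension $n$. Its punctured spectrum is therefore connected \cite[XIII, Th\'eor\`eme 2.1]{SGA2}. It follows that $X_2$ is unibranch at $o$.

Resolve the surface $X_2$ so that $(\alpha,\beta)$ is invertible and $\ddiv(\alpha\beta)$ has simple normal crossings. The fibre over $o$ is connected. For large $N_1$, the function $\psi=\alpha^{N_1}/\beta$ vanishes on each of its components. The points of indeterminacy of $\psi$ on this fibre are resolved by toric chains. Along each chain, $\psi$ is first zero, then non-constant on one curve, and then infinite. So the locus over $o$ where $\psi=0$ is connected.

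Hence the normalisation of the graph of $\psi$ has a single point over $(o,0)$. Since $u^{N_1}=\beta$ and $\mu^{N_1}=\psi$, this proves Step 1.

\begin{step}
Let $\Gamma_1$ be the geometric generic member of the family $\Gamma_\mu$. Then {\rm(1)} and {\rm(2)} can be achieved on $C_{\Gamma_1}$.
\end{step}

Let $\gamma$ be as in Lemma \ref{l-contact}, and let $N_2>4v(h)$ be a power of $p$. Let $\Gamma_v$ be the Taylor polynomial of $\pi\circ\gamma$ modulo $u^{N_2}$. Consider the family
\[
\Gamma_v(\lambda u)+\Gamma_1(u^{N_2}),\qquad\lambda\in\A^1.
\]
By Remark \ref{r-poly}(1), Lemma \ref{l-contact} applies at one puncture of its generic fibre. At all the other points of $Q$, use Proposition \ref{p-bounded}. The sum of these deformations, chosen independently, has defect at most $mA(v)+O(1)$. Take a limit at $\lambda=0$, and use Remark \ref{r-poly}(3).

\begin{step}
A limit at $\mu=0$ satisfies {\rm(1)}, {\rm(2)} and {\rm(3)}.
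\end{step}

We use Step 2 at the punctures and Proposition \ref{p-bounded} at the other points of $Q$. Then (1) and (2) follow from Lemma \ref{l-spread} and Remark \ref{r-poly}(3).

Let $\Sigma$ be the normalisation of the surface germ in Step 1. It is local, and its special fibre is reduced. It therefore stays normal and local under separable base change, and unibranch under purely inseparable base change. After a finite base change and normalisation, we may assume that its generic fibre is smooth and that the punctures are sections $c_i$.

Let $C_l$ be the branches of the special fibre. Mumford's intersection numbers \cite{Mum61} are positive, and we set
\[
\theta=\min_{i,l}\,(c_i\cdot C_l).
\]
This depends only on $\pi$, $z$ and $N_1$. Any further base change to a trait preserves normality and, by the projection formula, these numbers. Passing to $\Sigma_e$ does not change them either.

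Base change to a trait centred at the limit point $\xi_0$ in the variety $M$ of Lemma \ref{l-spread}. Each $g\mid h$ becomes a function on $\Sigma_e$ that vanishes on no $C_l$. Its orders along the $c_i$ add up to at least $mv(g)$. Its order on $C_l$ is therefore $(\ddiv g\cdot C_l)\ge\theta\,mv(g)$.
\end{proof}

\subsection{The homotopy}

Let $Y\to X$ be a quasi-resolution with reduced fibre $Y_o$. Let $Z\subset Y_o$ be the closure of the centre of $v_\infty$.

\begin{prop}\label{p-homotopy}
Fix a modification $Z_1\to Z$ and an integer $i_0\ge1$. Then there exist
\begin{itemize}
\item a morphism $V\to\cE$ of proper $k$-schemes and a closed subset $\partial\subset\cE$,
\item a family of trees $\cT\to\cE$, with a section $c$ and a morphism $f:\cT\to Y_o$, and
\item a closed subset $G\subset\cT$ that is a family of trees over $\partial$,
\end{itemize}
all with their reduced structures, such that the following hold. Here $\cE$ is regarded as a $Y_o$-scheme by $f\circ c$.
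\begin{enumerate}
\item $f|_G$ factors through $Z_1$.
\item $\sH^i(\cE)\to\sH^i(\partial)$ is injective for $i\le i_0$. For every algebraically closed $\Omega\supset k$ and every closed $\ell\subset(Y_o)_\Omega$, the map $\partial_\ell\to\cE_\ell$ is bijective on connected components.
\item $V\to Y_o$ is covering, and $\sH^*(Y_o)\to\sH^*(V)$ is injective.
\end{enumerate}
\end{prop}

\begin{proof}
\setcounter{step}{0}
\begin{step}
There are a smooth alteration $Y'\to Y$, a closed subset $V_1\subset Y'_o$ satisfying {\rm(3)}, and a power $N$ of $p$, such that each $x_i^N/h_0$ is regular near $V_1$ and vanishes on $V_1$.
\end{step}

Take a smooth finite cover of $Y$, and then a smooth alteration on which $\m$ is invertible and $V(h_0)$ has simple normal crossings. By Proposition \ref{p-coh}(1), the fibre $\bigcup D_i$ over $o$ satisfies (3).

Let $H_j$ be the other components of $V(h_0)$. Blow up the intersections of the strict transforms of $D_i$ and $H_j$, one pair at a time, and let $V_1$ be the strict transform of $\bigcup D_i$. At each stage, the new strict transform maps onto the old one with fibres a point or $\PP^1$. So $V_1$ satisfies (3). Near $V_1$ we have $V(h_0)=V(\m)$, which gives $N$. This proves Step 1.

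\medskip
Put $u_0=h_0^{1/N}$, and let $T$ be the normalisation of $\Spec R'[u_0,x/u_0]$. A Frobenius cover of a neighbourhood of $V_1$ maps to $T$, and each connected component of $V_1$ is contracted to a point. We carry out the construction for one such point $t_0$, and take a disjoint union at the end.

We now fix the constants. Lifting the functions that define $Z_1$, we find a modification $Y_1\to Y$ on which the closure of the centre of $v_\infty$ is $Z_1$. Having centre in $Z_1$ is an open condition on valuations. So there are a finite set $\Phi\ni x_1,\dots,x_n,z$ and $\epsilon_0>0$ such that a real valuation $w$, non-negative on $R'$, has centre in $Z_1$ whenever
\begin{equation}\label{e-near}
|w(g)-v_\infty(g)|<\epsilon_0\qquad(g\in\Phi).
\end{equation}
Choose $C_1$ with $w(x_1)\le C_1A(w)$ for all divisorial $w$, and put $\theta'=\theta v_\infty(\m)/(2C_1D)$. Choose $0<\epsilon<v_\infty(\m)/2$ with $3\epsilon(3N+1)<\theta'\epsilon_0$, and take $\Psi$ and $\delta$ from Lemma \ref{l-extremal}. Choose $v=\ord_E$ such that
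\[
v(g)\ge(v_\infty(g)-\delta)A(v)\qquad(g\in\Psi).
\]
It is centred at $o$. Finally, let $h$ be an admissible common multiple of the elements of $\Psi$.

Let $L>4\deg h$ be a multiple of $2N$, and let $b_*\in k^n$ be general. Over $T$, put
\[
a=x/u_0-u_0^{L-1}b_*,\qquad\Gamma=ua+u^Lb_*,\qquad\cC=C_\Gamma.
\]
At $t_0$ we have $\Gamma=u^Lb_*$, so near $t_0$ we are in the situation of \ref{n-section}, with $c_0=(t_0,0,0)$. Since $\Gamma(u_0)=x$, there is a section $(u_0,z)$ through $c_0$.

The map $x\mapsto u_0a=x-h_0^{L/N}b_*$ is \'etale at the origin, so the direction of $a$ is generic. By Remark \ref{r-poly}(2), Proposition \ref{p-line} applies at the punctures $c_j$ of the generic fibre. Put $\Lambda=mA(v)$, and let $w_j$ be the valuations that Lemma \ref{l-arc} attaches to the resulting deformation. For $e\gg0$, they satisfy the hypotheses of Lemma \ref{l-extremal}. Hence, for $g\in\Phi$,
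\begin{equation}\label{e-wj}
\begin{gathered}
\sum_jw_j(g)\ge(v_\infty(g)-\epsilon)\Lambda,\qquad A(w_j)\ge D\theta'\Lambda,\\
\sum_j|w_j(g)-A(w_j)v_\infty(g)|\le\epsilon\Lambda.
\end{gathered}
\end{equation}
The second inequality is Proposition \ref{p-line}(3) for $g=x_1$.

Use Proposition \ref{p-bounded} at the other points of $Q$. Lemma \ref{l-spread} gives $M\to T_e$ with $\df(M)\le\Lambda+O(1)$. Put $s=s_e(t_0)$, and consider the closed subset
\[
M^{\rm bad}=\{b\in M_{t_0}\mid \ord_{c_0}g(b)>(v_\infty(g)+\epsilon)\Lambda\text{ for some }g\in\Phi\}.
\]

\begin{step}
For $e\gg0$, every component of $M^{\rm bad}$ has codimension greater than $\delta\Lambda/2$ in $M$.
\end{step}

Otherwise, by Lemmas \ref{l-formal} and \ref{l-normal}, its generic point has defect at most $(1+\delta)\Lambda$ on the normalised fibre. Apply Lemma \ref{l-arc} at the branches through $c_0$. By Lemma \ref{l-spread}(3), the valuations obtained satisfy the hypotheses of Lemma \ref{l-extremal}. The first conclusion of that lemma contradicts the definition of $M^{\rm bad}$. This proves Step 2.

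\medskip
Substitute $u=u_0+u_0^{3N}\sigma$. Then $\Gamma(u)\equiv x\bmod h_0^3$. By Lemma \ref{l-newton}, an \'etale neighbourhood of $(t_0,0)$ in $T\times\A^1_\sigma$ maps to $\cC$, extending the section $(u_0,z)$. We pass to $T_e$ and $\cC_e$, and from now on write $u,u_0,\sigma$ for their $p^e$-th roots.

Compose this map with a realisation of $M$. Replace $M$ by a component of an \'etale neighbourhood of $s$ that contains the section, and replace $T$ accordingly. We obtain a smooth curve $\cD\to M$, \'etale over $M\times\A^1_\sigma$, a section $c=\{\sigma=0\}$, and a morphism $f:\cD\to X'$.

\begin{step}
After replacing $M$ by a subvariety containing the section, we may assume that $M$ is affine, $M^{\rm bad}\subset\{s\}$, $\dim M>i_0+2n+1$, and $f\circ c$ is the projection $M\to T_e\to X'$.
\end{step}

The last condition consists of $n+1$ equations, which hold on the section. The section meets $M_{t_0}$ only at $s$. We can therefore make $M^{\rm bad}$ finite by cutting with $\dim M^{\rm bad}$ hypersurfaces containing the section. A component of the intersection that contains the section has dimension at least $\delta\Lambda/2-n-1$, and $\Lambda\to\infty$ as $e\to\infty$. (If $M^{\rm bad}$ is empty, multiply $M$ by an affine space of large dimension instead.) Now fix $e$ and shrink around $s$. This proves Step 3.

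\medskip
Apply Lemma \ref{l-trees} to the rational maps $f:\cD\dashrightarrow Y_1$ and $\tau=\sigma/u_0:\cD\dashrightarrow\PP^1$. Let $\cT_1\subset\widetilde\cD$ be the inverse image of $\{\sigma=0\}$. It is a family of trees over $\widetilde M$, with a section $c$. For a geometric point $b$ of $\widetilde M$ over $t_0$, the tree $\cT_{1,b}$ maps to the fibre over $o$. It has a unique component $\ell_b$ on which $\tau$ is non-constant.

\begin{step}
If $b$ lies over $M_{t_0}\setminus\{s\}$, then $f(\ell_b)\subset Z_1$.
\end{step}

Base change to a trait $\Spec\MO$ centred at $b$. The component $\ell_b$ is the centre of the Gauss valuation $w$ in the variable $\tau$. Thus
\begin{equation}\label{e-gauss}
w(u)=w(u_0)>0,\qquad w(u-\alpha)\le(3N+1)w(u_0)\quad(\alpha\in\MO).
\end{equation}
Let $\Sigma$ be the normalisation of the henselisation of $(\cC_e)_\MO$ at $c_0$. Enlarging $\MO$, we may assume that the zeros of $h$ and $u$ on its generic fibre are smooth rational points.

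For such a point $y$, let $\Gr(y)\ge0$ be the value of $w$ on Mumford's pullback of the closure of $y$. It is zero if $y$ and $w$ belong to different components of $\Sigma$. For $g\in\Phi\cup\{u\}$, the divisor of $g$ has no vertical component, so
\[
w(g)=\sum_y\ord_y(g)\Gr(y).
\]
The function $u-u(y)$ vanishes at $y$. The function $u$ vanishes only at the punctures, to order at most $D$. By (\ref{e-gauss}), we obtain
\[
\Gr(y)\le(3N+1)w(u_0),\qquad D\sum_j\Gr(c_j)\ge w(u_0).
\]
Put $\lambda=\sum_jA(w_j)\Gr(c_j)$. By (\ref{e-wj}), $\lambda\ge\theta'\Lambda w(u_0)$.

Let $g\in\Phi$. It vanishes to order at least $w_j(g)$ at $c_j$. Since $b$ does not lie over $M^{\rm bad}$, it has at most $(v_\infty(g)+\epsilon)\Lambda$ zeros in total. By (\ref{e-wj}), at most $2\epsilon\Lambda$ zeros remain, and
\[
|w(g)-\lambda v_\infty(g)|\le3\epsilon\Lambda(3N+1)w(u_0)<\epsilon_0\lambda.
\]
The map $f$ is dominant by Step 3, so $w/\lambda$ restricts to a valuation of $k(X)$. It satisfies (\ref{e-near}), which proves Step 4.

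\begin{step}
The proposition holds.
\end{step}

Let $F\subset\widetilde M$ be the closure of the inverse image of $M_{t_0}\setminus\{s\}$. Let $G_1\subset\cT_1$ be the closure of the union of the curves $\ell_b$ in Step 4. Then $f(G_1)\subset Z_1$.

Every point of a fibre $G_{1,b'}$ lies on a limit of curves $\ell_b$ along a trait. Such a limit is connected and surjects onto $\PP^1_\tau$, so it contains $\ell_{b'}$. Thus $G_1\to F$ is a family of trees.

The point $t_0$ is locally cut out by $n$ equations. Apply Lemma \ref{l-lefschetz} to $M_0=M_{t_0}$ and $f\circ c:\widetilde M\to Y$, obtaining $\widetilde M'$, $\cE$ and $\partial$. Let $\cT$ and $G$ be the pullbacks of $\cT_1$ and $G_1$. Then (1) holds, and (2) follows by excision.

Finally, a smooth \'etale neighbourhood $U$ of the chosen component of $V_1$, in a Frobenius cover of $Y'$, maps to $T_e$. It therefore maps to $M$ by the section. Choose an alteration $U'\to U$ on which this map lifts to $\widetilde M'$, and let $V$ be the inverse image of the component. The two maps $U'\to Y$ agree, because they lift the same dominant map to $X'$. After taking the disjoint union over the components of $V_1$, we obtain (3) from Step 1 and Proposition \ref{p-coh}(1).
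\end{proof}

\section{Vanishing theorems}

\subsection{Rational chain connectedness}\label{ss-rcc}

\begin{thm}\label{t-rcc}
In Setting \ref{n-setting}, the fibre $Y_o$ of any quasi-resolution is rationally chain connected.
\end{thm}

\begin{proof}
Let $\Omega$ be algebraically closed of infinite transcendence degree over $k$. For points of $Y_o(\Omega)$, write $y\sim y'$ if they are joined by a chain of rational curves in $(Y_o)_\Omega$. This relation is a countable union of closed subsets of $Y_o\times Y_o$ defined over $k$.

By Proposition \ref{p-homotopy}, every class meets $Z$. Let $B\subset Y_o$ be a closed $k$-subvariety of minimal dimension that meets every class. We assume $\dim B>0$ and derive a contradiction.

Call a class \emph{generic} if it contains a $k$-generic point of $B$. Such a class contains no other kind of point of $B$: by specialisation, the closure of that point would meet every class. Every curve in $B_\Omega$ meets a hyperplane section defined over $k$. Hence
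\begin{equation}\label{e-finite}
\text{a closed subset of $B_\Omega$ contained in a generic class is finite.}
\end{equation}

\setcounter{step}{0}
\begin{step}
There is a closed subset $\cR\subset Y_o\times B$, consisting of equivalent pairs and surjecting onto $Y_o$, such that every generic class $\mathfrak y$ satisfies $\mathfrak y\times\{b\}\subset\cR$ for some $b\in B(\Omega)$.
\end{step}

Let $Z_1$ be the normalisation of $Z$. There are an alteration $Z_2\to Z_1$ and a morphism $\beta:Z_2\to B$ that sends each point to an equivalent one. Apply Proposition \ref{p-homotopy}, and put $G'=G\times_{Z_1}Z_2$. Let $\cR$ be the image of $G'$ under $(f\circ c,\beta)$.

Let $\ell\subset\mathfrak y$ be closed and connected. Let $\cE^1$ be a connected component of $\cE_\ell$ that meets the image of $V$. It meets that image over every point of $\ell$, since $V\to Y_o$ is covering. The part $G^1$ of $G$ over $\cE^1$ is connected. By (\ref{e-finite}), $\beta$ is constant on each connected component of $G'\times_GG^1$. Each of these components surjects onto $G^1$, since $Z_2\to Z_1$ is covering. So the set of values of $\beta$ is the same over every point of $G^1$.

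Let $\beta[\ell]$ be the union of these sets over all $\cE^1$. By Proposition \ref{p-homotopy}(2), applied also to the points of $\ell$, we have $\beta[y]=\beta[\ell]\ne\emptyset$ for every $y\in\ell$. Thus $\beta[y]$ is constant on $\mathfrak y$, and any element of it serves as $b$.

\begin{step}
There are an algebraically closed field $K\subset\Omega$ of finite transcendence degree over $k$, a smooth projective $K$-curve $F$, and a non-constant morphism $\varphi:F\to B_K$ with the following properties. For a $K$-generic point $\eta\in F(\Omega)$, the point $\varphi(\eta)$ is $k$-generic. For $e\gg0$, there is a morphism $f_e:F_e\to(Y_o)_K$ of degree $O(1)$ with $f_e(\eta)\sim\varphi(\eta)$.
\end{step}

Write $Y$ as the blow-up of an ideal $\mathfrak a\subset R'$, and measure degrees by $\MO_Y(1)=\mathfrak a\MO_Y$. Fix an admissible $h\in\mathfrak a$.

Choose a curve in $B_K$ through a $k$-generic point, and a surface in $Y_K$ that contains this curve and is not contained in $V(h)$. Normalise the image of the surface in $X_K$, and fibre it over a line so that no fibre has a component in $V(h)$. By semistable reduction, we obtain a family $\cC\to T$ as in \ref{n-section} over a smooth curve, with smooth generic fibre. It has a semistable modification that maps to $Y$, with a component $F$ over $c_0$ dominating the chosen curve.

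Let $\cD$ be an open subset of this modification, smooth over $T$, whose special fibre is a dense open subset $F^\circ\subset F$. After enlarging $K$ and localising $T$, choose a section $c$ of $\cD$, not contained in $V(h)$, through a point $y_0\in F^\circ$ such that $\varphi(y_0)$ is $k$-generic.

Proposition \ref{p-bounded} and Lemma \ref{l-spread} give $M\to T_e$ of defect $O(1)$. Put $s=s_e(t_0)$. A realisation of $M$ gives a morphism $f$ to $X'$ on an \'etale neighbourhood of $s\times F_e^\circ$ in $M\times_{T_e}\cD_e$. Pass to an \'etale neighbourhood of $s$, impose the $n+1$ equations $f\circ c=\varphi_e\circ c$, and take a component containing the section. The defect is still $O(1)$. Apply Lemma \ref{l-trees} to obtain $f:\widetilde\cD\to Y$. For $b\in\widetilde M$ over $t_0$, the main component of the fibre gives a morphism $f_b:F_e\to Y_o$.

Choose a curve in $\widetilde M$ dominating the section, and a point $b_0$ on it over $s$. Then $f_{b_0}=\varphi_e$. Let $S$ be the connected component of $\widetilde M_s$ containing $b_0$. By Stein factorisation, some point $b_2$ lying over a generic point of $M_{t_0}$ specialises to a closed point $b_1\in S$. We set $f_e=f_{b_1}$.

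Let $g$ be a general linear combination of generators of $\mathfrak a$, one of which is $h$. As a section of $f^*\MO_Y(1)$, it has $\deg f_{b_2}$ zeros on the main component over $b_2$. Along a trait centred at $b_2$, these lift to zeros on the generic fibre that specialise to $c_0$. Hence
\[
\deg f_e\le\deg f_{b_2}\le\ord_{c_0}h(b_2).
\]
The right hand side is $O(1)$, by Lemmas \ref{l-formal}, \ref{l-arc} and \ref{l-normal} and the uniform klt condition.

Let $\mathcal G\subset\widetilde\cD$ be the inverse image of $S\times F^\circ_e$. It is proper over $F^\circ_e$, with connected fibres. Its fibre over $y_0$ is a union of trees, each containing a point that maps to $\varphi(y_0)$. By (\ref{e-finite}), the image of $\mathcal G\times_{Y_o}\cR$ in $F^\circ_e\times B$ has finite fibre over $y_0$, and hence over $\eta$. Thus the connected scheme $\mathcal G_\eta$ is a finite union of closed subsets, each mapping into one class. It therefore maps into a single class, and $f_{b_1}(\eta)\sim f_{b_0}(\eta)$.

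\begin{step}
Steps 1 and 2 contradict each other.
\end{step}

Let $\hgt$ be the geometric height on $Y_o(\overline{K(F)})$, that is, the degree divided by the degree of the field extension. There is a constant $C$ such that $\hgt(b)\le C\hgt(y)$ whenever $(y,b)\in\cR$ and $\cR$ is finite over $y$. This follows by noetherian induction. Indeed, on a subvariety of $\cR$ containing such a point, $\mathrm{pr}_1^*\MO(1)$ is big, so a multiple of it exceeds $\mathrm{pr}_2^*\MO(1)$ by an effective divisor.

Take $b$ as in Step 1 for the class of $\varphi(\eta)$. By (\ref{e-finite}), $b$ is algebraic over $k(\varphi(\eta))$. Both points are $k$-generic in $B$, so $\varphi(\eta)$ is also algebraic over $k(b)$. Hence $b\notin B(K)$, and $\hgt(b)>0$. On the other hand, $(f_e(\eta),b)\in\cR$, so
\[
\hgt(b)\le Cp^{-e}\deg f_e\longrightarrow0.
\]
This is a contradiction. Thus $B$ is a point.
\end{proof}

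\subsection{Klt singularities}

\begin{thm}\label{t-local}
Let $(X,\Delta)$ be a uniformly klt pair over a perfect field $k_0$ of characteristic $p>0$. Then every quasi-resolution $Y\to X$ is $W\MO$-acyclic.
\end{thm}

\begin{proof}
We may assume $\dim X\ge2$, since otherwise $Y=X$. By excision and noetherian induction, it suffices to find, in every subvariety $Z_0\subset X$, a dense open subset $U$ with $H^*_c(U)\simeq H^*_c(Y\times_XU)$.

Define $k$ and $\sH$ from $Z_0$ as in \ref{n-H}, and let $o\in X(k)$ be the tautological point. By Lemma \ref{l-uklt}, a neighbourhood of $o$ in $X_k$ is as in Setting \ref{n-setting}. We claim that
\[
\sH^i(\Spec k)\to\sH^i(Y_o)
\]
is bijective for every $i$. Only finitely many $i$ are relevant. So the claim gives $H^*_c(S)\simeq H^*_c(Y\times_XS)$ for large $S$, and (\ref{e-inv}) gives the required $U$.

Fix $y_0\in Y_o(k)$, and let $\alpha\in\sH^i(Y_o)$ vanish at $y_0$. We have to show that $\alpha=0$.

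By Theorem \ref{t-rcc}, the geometric generic point of $Z$ is joined to $y_0$ by a chain of rational curves. By Lemma \ref{l-trees}, over an alteration $Z_2\to Z$ each link extends to a family of trees that maps to $Y_o$ and has two sections. By Proposition \ref{p-coh}(2), the two sections induce the same map on $\sH^i$. Hence $\alpha$ vanishes on $Z_2$. By flattening, after modifying $Z_2$ we may assume that it is finite over a normal modification $Z_1$ of $Z$. By Proposition \ref{p-coh}(1), $\alpha$ vanishes on $Z_1$.

Apply Proposition \ref{p-homotopy} to $Z_1$, with $i_0\ge i$. Then $f^*\alpha$ vanishes on $G$. The restriction map
\[
\sH^i(\cT)\simeq\sH^i(\cE)\to\sH^i(\partial)\simeq\sH^i(G)
\]
is injective, so $f^*\alpha=0$. Pulling back along $V\to\cE\xrightarrow{c}\cT$, we see that $\alpha$ vanishes on $V$. Therefore $\alpha=0$.
\end{proof}

\subsection{Log Fano contractions}

\begin{thm}\label{t-fano}
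Let $f:X\to S$ be a projective morphism of varieties over a perfect field of characteristic $p>0$, with $f_*\MO_X=\MO_S$. Assume that $(X,\Delta)$ is uniformly klt and that $-(K_X+\Delta)$ is $f$-nef and $f$-big. Then $f$ is $W\MO$-acyclic.
\end{thm}

\begin{proof}
We may assume that $S$ is affine. Write $-(K_X+\Delta)\sim_\Q H+E$, with $H$ ample and $E$ effective. For small rational $\epsilon>0$, the pair $(X,\Delta+\epsilon E)$ is uniformly klt and $-(K_X+\Delta+\epsilon E)$ is ample. So we may assume that $L=\MO_X(-r(K_X+\Delta))$ is a very ample invertible sheaf for some $r>0$. Consider the modification of normal varieties
\[
\mathbb L=\Spec_X\bigoplus_{m\ge0}L^m\longrightarrow C=\Spec\bigoplus_{m\ge0}H^0(X,L^m).
\]
The inverse image of $S\subset C$ is the zero section $X_0$. Let $\Delta_{\mathbb L}$ be the pullback of $\Delta$. Then
\[
K_{\mathbb L}+\Delta_{\mathbb L}+\left(1-\tfrac1r\right)X_0\sim_\Q0.
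\]
Hence this divisor is the pullback of its pushforward $K_C+\Delta_C$, where $\Delta_C$ is effective. By Lemma \ref{l-uklt}, the pair $(C,\Delta_C)$ is uniformly klt.

Let $Y\to X$ be a quasi-resolution. Then $\mathbb L\times_XY\to C$ is a quasi-resolution, and its reduced restriction over $S$ is $Y\to S$. By Theorem \ref{t-local}, both $Y\to S$ and $Y\to X$ are $W\MO$-acyclic. Therefore so is $f$.
\end{proof}

Theorem \ref{intro-1} is the case $S=\Spec k$, together with the trace formula.

\end{document}
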